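\documentclass[12pt,reqno,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}{{\rm per}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Continuum Limit beyond Shocks]{The Continuum Limit of an Atomistic Chain with Periodic Boundary Condition beyond the Formation of Shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cauchy--Born model describes the motion of an atomistic chain as long as the macroscopic solution is smooth. We determine the continuum limit of a periodic nearest neighbour chain at all later times as well, in two regimes. For the Toda potential, perturbed by a term that is small compared with the interatomic spacing $\eps$, we treat data of finite amplitude and arbitrary shape, including thermal data. For any stable potential with a nonzero cubic term, such as the Lennard-Jones potential, we treat strain amplitudes between $\eps^2$ and $\eps^{13/11}$. In both regimes the limit is characterized by a monotone boundary value problem for one harmonic function. In the second regime the one-way higher order continuum model, the Korteweg--de Vries equation, remains correct after shocks have formed, while the Cauchy--Born entropy solution can be wrong at leading order. As a consequence, the zero dispersion limit of the periodic Korteweg--de Vries equation exists for every initial datum in $L^2$.
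\end{abstract}

\maketitle

\section{Introduction}

The passage from atomistic models to nonlinear elasticity is well understood for smooth deformations. The Cauchy--Born model is then accurate to second order in the interatomic spacing $\eps$, in statics and in dynamics \cite{BLL,EM,OT,Braun}. Strain gradient models were introduced to capture finer effects, notably the dispersion of waves \cite{AG}. Wang, Wang and Zhang \cite{WWZ} proved that such a model approximates the smooth equilibria of a periodic chain to fourth order.

In these results the higher order terms improve an approximation that is already valid. They become essential once the Cauchy--Born solution develops a shock. The chain cannot dissipate energy, and it responds with rapid oscillations. What its continuum limit then is has been asked since von Neumann; see \cite{Lax,DHM,BJ}.

Answers are available for integrable models. Lax and Levermore \cite{LL} found the zero dispersion limit of the Korteweg--de Vries (KdV) equation, and Venakides \cite{Ven} studied periodic data. Deift and McLaughlin \cite{DM} obtained a continuum limit of the Toda chain, and the Toda shock problem was solved in \cite{VDO}. These works use exact solution formulas and restrict the shape of the data, typically to a single hump or step. General data have been treated for the Benjamin--Ono equation \cite{Ger}. For the Toda chain in a general state, the kinetic equation of generalized hydrodynamics is expected to hold \cite{El,Spohn}. It has been derived for hard rods \cite{BDS} and for the box-ball system \cite{CS}, and its effective velocities have been verified for the Toda chain in thermal equilibrium \cite{Agg}.

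Less is known for non-integrable potentials. The KdV approximation has been justified for strains of size $\eps^2$ \cite{SW,BP,KL}, where dispersion prevents breaking. For a larger strain $\kappa^2\gg\eps^2$, the usual Gronwall argument loses a factor $\exp(C\kappa/\eps)$ after the breaking time.

The purpose of this paper is to establish the continuum limit for all macroscopic times, with no restriction on the shape of the data, by a method that tolerates non-integrable forces. We prove the following.
\begin{enumerate}
\item[(I)] For the Toda potential with a perturbation of size $o(\eps)$, and data with bounded energy per atom, the strain, the velocity and the local density of states converge weakly at every time. The limit depends only on the weak limits of the initial strain, assumed to be a function, and of the initial density of states.
\item[(II)] For a general potential with positive quadratic term and nonzero cubic term, and arbitrary $L^2$ profiles of amplitude
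\[
\eps^2\ll\kappa^2\ll\eps^{13/11},
\]
the two sound waves converge weakly at all times on the scale of the breaking time. The limit of each is the zero dispersion limit of KdV, which in particular exists for all $L^2$ data.
\end{enumerate}
To our knowledge, (II) is the first identification of the continuum limit of a fixed non-integrable chain at macroscopic times after breaking, and (I) is new even without the perturbation.

The main new ingredient is the pointwise identity \eqref{eq:identity}, which holds in every configuration and takes the place of a local equilibrium assumption. Several other ingredients are borrowed. The comparison of a general chain with the Toda chain goes back to \cite{FFM}, and the diagonal Green's function is used as a conserved density in \cite{KV}. Lemma~\ref{lem:CR} is a local form of the Thouless formula and of identities from Kotani theory \cite{Simon}. Our limit problem is modelled on the variational problem of \cite{LL} and on the integrated form of generalized hydrodynamics in \cite{DSY,HD}.

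\subsection{Outline}
In \S\ref{sec:prelim} we collect results on Jacobi operators. In \S\ref{sec:model} we introduce the chain, its continuum approximations and the limit problem. Consistency with the limit problem is analysed in \S\ref{sec:error}, and its stability in \S\ref{sec:stab}. The main results, Theorems~\ref{thm:main} and~\ref{thm:kdv}, are stated and proved in \S\ref{sec:conv}. We compare the limit with the Cauchy--Born solution in \S\ref{sec:ex}, and discuss open problems in \S\ref{sec:concl}.

\subsection{Summary of notations}
Let $\T=\R/\Z$, and let $\C_+$ be the upper half plane, with variable $\zeta=\lambda+i\eta$. A \emph{sector} is a set $\{\eta\ge c|\zeta|,\ |\zeta|\ge1\}$ with $c>0$. We write $2\partial_\zeta=\partial_\lambda-i\partial_\eta$ and use principal square roots. The norm and basis of $\ell^2(\Z)$ are $\|\cdot\|$ and $e_n$. The mean over a spatial period is $\av{\cdot}$. Constants in $\lesssim$ are independent of $\eps$, of time and of the lattice site. Unless another limit is indicated, $o(\cdot)$ refers to $\eps\to0$, locally uniformly in $\zeta\in\C_+$.

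\section{Preliminary Results for Periodic Jacobi Operators}\label{sec:prelim}

\subsection{Two counting functions}
Let $(r_n,v_n)_{n\in\Z}$ be real and $N$-periodic. Put $a_n=e^{r_n/2}$ and
\[
(Lu)_n=a_nu_{n+1}+v_nu_n+a_{n-1}u_{n-1},\qquad W_n(u,w)=a_n(u_{n+1}w_n-u_nw_{n+1}),
\]
so that $W_n(u,w)-W_{n-1}(u,w)=w_n(Lu)_n-u_n(Lw)_n$. For $z\in\C_+$ let
\[
\beta=\Im z,\qquad G=(z-L)^{-1}\ \text{on }\ell^2(\Z),\qquad g_n=G_{nn}.
\]
By Floquet theory \cite[Chapters 2 and 7]{Teschl}, the equation $Lu=zu$ has solutions $\phi,\psi$, holomorphic in $z$, such that for some $q=q(z)\in(0,1)$
\[
G_{jk}=\phi_j\psi_k\ \ (j\le k),\quad W_n(\phi,\psi)=1,\quad |\phi_{n-N}|=q|\phi_n|,\quad |\psi_{n+N}|=q|\psi_n|.
\]
We are free to \emph{normalize} them, that is, to multiply $\phi$ and divide $\psi$ by a nonvanishing holomorphic function of $z$.

A sequence is identified with the function of $s\in\R$ equal to its $n$th term on $(n-1,n]$, and a prime denotes $\partial_s$. Define
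\[
A(s)=\int_{-\infty}^s|\phi|^2,\qquad B(s)=\int_s^\infty|\psi|^2,\qquad y=\tfrac14\log\frac AB .
\]
Let $c$ be the piecewise linear function with $c(n)=W_n(\partial_z\phi,\psi)$, and let $h=-\Im c$. The function $y$ measures the growth of solutions along the chain, while $h$ counts states with energy near $\Re z$. Summation of the Wronskian identity gives
\begin{equation}\label{eq:green}
\beta A(n)=a_n\Im(\phi_{n+1}\bar\phi_n),\qquad \beta B(n)=-a_n\Im(\psi_{n+1}\bar\psi_n),
\end{equation}
so $\phi$ and $\psi$ have no zeros. Since $(L-z)\partial_z\phi=\phi$, we have on the $n$th cell
\begin{equation}\label{eq:dens}
c'=g_n,\qquad h'=\beta\|Ge_n\|^2=\beta(A'B-AB')=4\beta AB\,y'>0 .
\end{equation}
Also $y(s+N)-y(s)=-\log q$.

\begin{lemma}\label{lem:CR}
{\rm(a)} $|2\partial_zy-c|\le2/\beta$. In particular $2\partial_z\av{y'}=\av g$.

{\rm(b)} If $|\Re z|\le2$ and $\beta\ge1$, then
\[
\big\langle|y(n)-y(n-1)-\log\beta+\tfrac14(r_{n-1}+r_n)|\big\rangle\lesssim\beta^{-1}\av{1+|v|+e^r}.
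\]
\end{lemma}

\begin{proof}
(a) The sequence $\partial_z\phi+G(1_{\le n}\phi)$ solves $Lu=zu$ at the sites $\le n$ and decays at $-\infty$. It is therefore a multiple of $\phi$ at the sites $\le n+1$. The multiple is $c(n)$, because $G(1_{\le n}\phi)$ is proportional to $\psi$ at the sites $\ge n$. Pairing with $1_{\le n}\phi$ and using $\|G\|\le1/\beta$ gives
\[
|\partial_zA(n)-c(n)A(n)|\le A(n)/\beta .
\]
As $A$ is linear on each cell and $|g_n|\le1/\beta$, we get $|\partial_z\log A-c|\le2/\beta$ for all $s$. Since $W_n(\phi,\partial_z\psi)=-c(n)$, the same argument gives $|\partial_z\log B+c|\le2/\beta$. This proves the inequality. The identity follows on averaging over many periods.

(b) The ratios $\omega_n=a_n\phi_{n+1}/\phi_n$ satisfy $\omega_n=z-v_n-a_{n-1}^2/\omega_{n-1}$ and $\Im\omega_n=\beta A(n)/|\phi_n|^2$. Hence $\beta\le\Im\omega_n\le|\omega_n|\le\beta+2+|v_n|+a_{n-1}^2$. Insert these bounds in
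\[
\log\frac{A(n)}{A(n-1)}=2\log|\omega_{n-1}|-r_{n-1}+\log\frac{\Im\omega_n}{\Im\omega_{n-1}},
\]
and argue symmetrically for $B$.
\end{proof}

\subsection{Local estimates}
Let $k_n=\max\{|\phi_n|^2/A(n),\,|\psi_n|^2/B(n-1)\}\le1$. From $\|Ge_n\|^2\ge|\psi_n|^2A(n)$ and $\beta\|Ge_n\|^2\le|g_n|$ we obtain
\begin{equation}\label{eq:k}
|g_n|\le k_n^{1/2}\|Ge_n\|,\qquad\|Ge_n\|\le k_n^{1/2}/\beta .
\end{equation}
For small $r,v$ and $z$ near $2$, more is true. Let $\rho_j=|a_j-1|+|v_j|+|z-2|$. Let $\ell_n$ be the largest integer $\ell$ with $\ell\sum_{|j-n|\le\ell}\rho_j\le c_0$, where $c_0$ is a small absolute constant.

\begin{lemma}\label{lem:local}
Suppose $\ell=\ell_n\ge3$, and let $\Pi=e_ne_n^T-e_{n+1}e_{n+1}^T$. Then $k_n\lesssim\ell^{-1}$ and
\[
\frac{\|G\Pi\phi\|}{A(n)^{1/2}}+\frac{\|G\Pi\psi\|}{B(n)^{1/2}}+\beta\sum_j|(G\Pi G)_{jj}|\lesssim\frac1{\beta\ell^2}.
\]
\end{lemma}

\begin{proof}
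If $Lu=zu$ and $d_j=a_j(u_{j+1}-u_j)$, then $d_j-d_{j-1}=(z-v_j-a_j-a_{j-1})u_j$. Sum twice. On $|j-n|\le\ell$, the solution differs from $u_n+(j-n)d_n$ by at most $Cc_0(\max|u|+\ell|d_n|)$, with the maximum taken over that window. For small $c_0$ it follows that
\begin{equation}\label{eq:loc}
|u_n|^2+\ell^2|u_{n+1}-u_n|^2\lesssim\ell^{-1}\sum_{j\in I}|u_j|^2
\end{equation}
both for $I=(n-\ell,n]$ and for $I=(n,n+\ell]$. This bounds $k_n$.

Let $d=e_{n+1}-e_n$. We have $d^TGd=(d^T\phi)(d^T\psi)+1/a_n$ and $\|Gd\|^2\ge|d^T\psi|^2A(n)$. Thus
\[
\beta\|Gd\|^2=-\Im d^TGd\lesssim\ell^{-3/2}A(n)^{1/2}|d^T\psi|\le\ell^{-3/2}\|Gd\|,
\]
so $\|Gd\|\lesssim\beta^{-1}\ell^{-3/2}$. Now write $-\Pi=de_n^T+e_nd^T+dd^T$ and use \eqref{eq:k} and \eqref{eq:loc}.
\end{proof}

\section{Atomistic Model and its Continuum Approximations}\label{sec:model}

\subsection{The atomistic model}
Let $\eps=1/N$. The strains $r_n$ and velocities $v_n$ of an $N$-periodic chain obey
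\begin{equation}\label{eq:chain}
\dot r_n=v_{n+1}-v_n,\qquad\dot v_n=V'(r_n)-V'(r_{n-1}),
\end{equation}
where the dot denotes differentiation in the microscopic time $\tau$. We use the macroscopic variables
\begin{equation}\label{eq:scale}
x=\eps(s+\sigma\tau),\qquad t=\eps\kappa^2\tau,\qquad z=2\sigma+\kappa^2\zeta,
\end{equation}
and regard $r^\eps=r/\kappa^2$, $v^\eps=v/\kappa^2$, $g^\eps=\kappa g$ and $k^\eps=k/\kappa$ as functions of $x\in\T$ and $t\ge0$. We consider a sequence of solutions with $\eps\to0$ in one of two regimes.

\medskip\noindent
\textbf{Regime I (finite amplitude).} Here $\kappa=1$, $\sigma=0$ and
\[
V(r)=e^r-r-1+\gamma_\eps\tilde V(r),\qquad\gamma_\eps=o(\eps),
\]
where $\tilde V\in C^2(\R)$ and $|\tilde V|+|\tilde V'|\lesssim1+|r|+e^r$. At $t=0$ we assume that $\av{v^2+e^r+|r|}\lesssim1$ and that, weakly as measures on $\T$,
\begin{equation}\label{eq:data}
r^\eps\rightharpoonup r_0\in L^1(\T),\qquad g^\eps\rightharpoonup\int\frac{\nu_x(d\lambda')}{\zeta-\lambda'}\quad(\zeta\in\C_+)
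\end{equation}
for some probability measures $\nu_x$. These form the initial local density of states. The second condition always holds along a subsequence, and the energy bound gives $\int_\T\int\lambda^2\nu_x(d\lambda)\,dx<\infty$.

\medskip\noindent
\textbf{Regime II (general potential).} Here $\sigma=1$, the potential is $C^4$ near $0$, and
\[
V(r)=\tfrac12r^2+\tfrac16r^3+O(r^4),\qquad\eps^2\ll\kappa^2\ll\eps^{13/11}.
\]
At $t=0$ we assume that $r^\eps,v^\eps$ have mean zero and converge in $L^2(\T)$ to $r_0,v_0$. We put
\[
w_0=r_0+v_0,\qquad\nu_x(d\lambda)=\frac{1_{\{\lambda<w_0(x)\}}\,d\lambda}{2\pi\sqrt{w_0(x)-\lambda}}.
\]

Any $C^4$ pair potential $\varphi$ with $\varphi''(F)>0$ and $\varphi'''(F)\ne0$ at the mean spacing $F$ has this form: write the bond length as $F+r\varphi''(F)/\varphi'''(F)$ and rescale time. The frame \eqref{eq:scale} follows the sound wave $r+v$. The other wave, $r-v$, is covered by the symmetry $(r_n,v_n)\mapsto(r_{-n},-v_{1-n})$.

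Energy conservation gives global solutions. In Regime I it preserves the bound on $\av{v^2+e^r+|r|}$. In Regime II it gives
\begin{equation}\label{eq:E}
\sum_{n=1}^N(r_n^2+v_n^2)\lesssim E:=\kappa^4/\eps\to0 .
\end{equation}
In both regimes $\av r$ and $\av v$ are conserved, and $\delta:=\eps/\kappa\to0$.

\subsection{The continuum approximations}
For a displacement $u(s)$, the Cauchy--Born energy is $\int V(u')$. The higher order energy of \cite{AG,WWZ} is $\int V(u'+\frac1{24}u''')$. In Regime II, the formal one-way reductions of their equations of motion for $w=r^\eps+v^\eps$ are, respectively,
\begin{align}
w_t&=\tfrac14ww_x,\label{eq:cb}\\
w_t&=\tfrac14ww_x+\tfrac{\delta^2}{24}w_{xxx}.\label{eq:kdv}
\end{align}
Smooth solutions of \eqref{eq:cb} break at $t=4/\max w_0'$.

\subsection{A priori bounds and initial data}

\begin{lemma}\label{lem:bounds}
For small $\eps$, locally uniformly in $\zeta$,
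\begin{equation}\label{eq:kbound}
|g^\eps|\le k^\eps/\eta,\qquad\av{(k^\eps)^4}\lesssim1+|\zeta|^2 .
\end{equation}
In each sector the following hold at all times, up to terms $o(1)$, with remainders measured in $L^1(\T)$. In Regime I,
\begin{equation}\label{eq:expI}
g^\eps=\zeta^{-1}+v^\eps\zeta^{-2}+O(|\zeta|^{-3}),\qquad\av{(\zeta-v^\eps)g^\eps}=1+O(|\zeta|^{-2}).
\end{equation}
In Regime II,
\begin{equation}\label{eq:expII}
\begin{gathered}
g^\eps=\tfrac12\zeta^{-1/2}+\tfrac14\tilde w^\eps\zeta^{-3/2}+O(|\zeta|^{-5/2}),\\
\av{(\zeta-v^\eps)g^\eps}=\tfrac12\zeta^{1/2}+O(|\zeta|^{-5/6}),
\end{gathered}
\end{equation}
where $\av{|\tilde w^\eps|}\lesssim1$ and $\tilde w^\eps-r^\eps-v^\eps\to0$ in distributions.
\end{lemma}

\begin{proof}
The first bound is \eqref{eq:k}. In Regime I we have $k^\eps\le1$. Moreover $g_n$ is the Cauchy transform of a probability measure with mean $v_n$ and second moment $v_n^2+a_n^2+a_{n-1}^2$, which gives \eqref{eq:expI}.

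In Regime II we have $1\ll\ell_n\ll N$. Let $\mathcal M$ be the centred maximal function of $|r|+|v|$. The maximality of $\ell_n$ and \eqref{eq:E} imply
\begin{equation}\label{eq:ell}
\ell_n^{-2}\lesssim\kappa^2|\zeta|+\min\{\mathcal M_n,E^{2/3}\}.
\end{equation}
Since $\av{\mathcal M^2}\lesssim\kappa^4$, Lemma~\ref{lem:local} gives \eqref{eq:kbound}.

Let $L_0,G_0$ correspond to $r=v=0$, and let $D=L-L_0$. With $z=2\cosh\vartheta$, $\Re\vartheta>0$, we have $(G_0)_{jk}=g^0e^{-\vartheta|j-k|}$, where $g^0=1/(2\sinh\vartheta)$. Also $\|G_0e_0\|^2\le|g^0|/\beta$. Expand
\[
g_n=g^0+(G_0DG_0)_{nn}+(G_0DGDG_0)_{nn}.
\]
The mean modulus of the last term is at most $\beta^{-1}\av{\|DG_0e_n\|^2}\lesssim\kappa^4|g^0|\beta^{-2}$. The middle term is a sum of convolutions of $v$ and $2(a-1)=r+O(r^2)$ with kernels of $\ell^1$ norm at most $|g^0|/\beta$. For fixed $\zeta$ we have $\vartheta\sim\kappa\sqrt\zeta$, so these kernels have width $O(1/\kappa)=o(N)$ and sum $(1+o(1))/(4\kappa^3\zeta^{3/2})$. This proves the first formula in \eqref{eq:expII}.

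In a sector, $g^\eps-\frac12\zeta^{-1/2}$ is thus $O(|\zeta|^{-3/2})$ in $L^1$, and it is $O(|\zeta|^{-1/2})$ in $L^4$ by \eqref{eq:kbound}. Hence it is $O(|\zeta|^{-5/6})$ in $L^2$. The second formula follows, since $\av r=\av v=0$. For later use, the same expansion gives, for every $z\in\C_+$,
\begin{equation}\label{eq:meang}
|\av g-g^0|\lesssim\kappa^4|g^0|(\beta^{-1}+\beta^{-2}).\qedhere
\end{equation}
\end{proof}

The macroscopic counting functions are
\[
Y^\eps=\delta y,\qquad Z^\eps=\delta\kappa^2c,\qquad H^\eps=-\Im Z^\eps .
\]
They depend on $(\zeta;x,t)$ with $x\in\R$. Both $Y^\eps$ and $H^\eps$ increase strictly in $x$, and
\begin{equation}\label{eq:CR}
\partial_xZ^\eps=g^\eps,\qquad|2\partial_\zeta Y^\eps-Z^\eps|\le2\delta/\eta .
\end{equation}
At $t=0$ we normalize $\phi,\psi$ so that $Z^\eps(\cdot\,;0,0)=0$ and $Y^\eps(i;0,0)=0$. For $\xi\in\R$ define
\[
Y_0(\zeta;\xi)=
\begin{cases}
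\displaystyle\int_0^\xi\Big(\int\log|\zeta-\lambda'|\,\nu_x(d\lambda')-\tfrac12r_0(x)\Big)dx&\text{in Regime I},\\[3mm]
\displaystyle\int_0^\xi\Re\sqrt{\zeta-w_0(x)}\,dx&\text{in Regime II}.
\end{cases}
\]
Let $Z_0=2\partial_\zeta Y_0$ and $H_0=\partial_\eta Y_0$. Their values at $\xi=1$ are denoted by $Y_\per,Z_\per,H_\per$.

\begin{lemma}\label{lem:data}
{\rm(a)} Suppose in Regime I that $(r^\eps,e^{r^\eps/2},v^\eps)\to(r_0,e^{r_0/2},v_0)$ in $L^1\times L^2\times L^2$ at $t=0$. Then \eqref{eq:data} holds, and $\nu_x$ is the arcsine law on the interval with endpoints $v_0(x)\pm2e^{r_0(x)/2}$.

{\rm(b)} In both regimes, $(Y^\eps,Z^\eps)(\zeta;\xi,0)\to(Y_0,Z_0)(\zeta;\xi)$ for all $\zeta$ and $\xi$. In particular $Y_0$ is nondecreasing in $\xi$, and $Y_\per,H_\per>0$ on $\C_+$.
\end{lemma}

\begin{proof}
We first show that $g^\eps$ tends in $L^1$ to $((\zeta-v_0)^2-4e^{r_0})^{-1/2}$ in case (a), with the branch asymptotic to $1/\zeta$, and to $\frac12(\zeta-w_0)^{-1/2}$ in Regime II. Suppose the data are samples of continuous functions. Let $\tilde L$ have constant coefficients frozen at the site $n$, so that $\kappa\tilde g_n$ has the asserted limit. Then
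\[
\kappa|g_n-\tilde g_n|\le\kappa\|Ge_n\|\,\|(L-\tilde L)\tilde Ge_n\|=(k_n/\kappa)^{1/2}o(1),
\]
because $\tilde Ge_n$ decays exponentially on the scale $1/\kappa\ll N$. General data are approximated by such samples. Indeed, for two periodic operators,
\[
\kappa\av{|g-\tilde g|}\le\kappa\eps\sum_{n=1}^N\sum_{|j-n|\le1}|L_{nj}-\tilde L_{nj}|\,\|Ge_n\|\,\|\tilde Ge_j\|.
\]
By \eqref{eq:k} and \eqref{eq:kbound}, this is at most $C(\zeta)\kappa^{-2}$ times the $L^2(\T)$ distance between their coefficients. This proves (a), and the convergence of $Z^\eps$ in both regimes.

In Regime II we also need the mean of $y'$. By Lemma~\ref{lem:CR}(b), $\av{y'}-\Re\vartheta\to0$ as $z=2+i\beta\to\infty$, for fixed $\eps$. Integrate \eqref{eq:meang} along this line, on which $|g^0|\le\min\{\beta^{-1/2},\beta^{-1}\}$. We get
\begin{equation}\label{eq:meanY}
\av{\partial_xY^\eps(i\eta)}=\Re\sqrt{i\eta}+O(\eta^{-3/2})+o(1).
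\end{equation}

By this, Lemma~\ref{lem:CR}(b) and \eqref{eq:CR}, the positive measures $\partial_xY^\eps(\zeta;\cdot,0)$ are bounded in both regimes. By \eqref{eq:CR}, any subsequential limit equals $\partial_xY_0+\mu$ with a measure $\mu$ independent of $\zeta$. In Regime I, Lemma~\ref{lem:CR}(b) with $\zeta\to i\infty$ shows that $\mu=0$. In Regime II, taking $\zeta=\lambda+i$ with $\lambda\to-\infty$ shows that $\mu\ge0$, and \eqref{eq:meanY} shows that $\mu(\T)=0$. The limit has no atoms and $Y^\eps(\zeta;0,0)\to0$, so the primitives converge. Finally $Y_\per$ and $H_\per$ are nonnegative, harmonic and not identically zero.
\end{proof}

\begin{remark}
Part (a) covers the cell averages of any macroscopic data of finite energy. Regime I also includes local Gibbs states of the Toda chain, in which the $(r_n,v_n)$ are independent with parameters depending continuously on $x$. There $g_n$ is approximated in mean by functions of finitely many neighbouring sites. The law of large numbers then gives \eqref{eq:data} in probability, and our conclusions hold in probability.
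\end{remark}

\subsection{The limit problem}\label{sec:limit}
We extend functions on $\C_+$ evenly across $\R$. Then $\Delta Y_0(\cdot\,;\xi)=2\pi\int_0^\xi\nu_x\,dx$. Write
\[
\nu=\int_0^1\nu_x\,dx,\qquad\int_0^\xi\nu_x\,dx=m_0(\cdot\,;\xi)\,\nu .
\]
Suppose $Y$ is locally integrable and $\Delta Y=2\pi m\nu$ with $m\in L^1_{\rm loc}(\nu)$. Then for $\nu$-almost every $\lambda$, the function $Y$ has a finite nontangential limit $Y(\lambda)$, and
\begin{equation}\label{eq:fatou}
\liminf_{\eta\to0}H_\per(\lambda+i\eta)>0,\qquad\lim_{\eta\to0}\frac{\partial_\eta Y}{H_\per}(\lambda+i\eta)=m(\lambda).
\end{equation}
Indeed, $Y$ is locally the logarithmic potential of a restriction of $m\nu$ plus an even harmonic function. The potentials of compact restrictions of $\nu$ are locally bounded, because $Y_\per\ge0$. By Fubini's theorem those of $|m|\nu$ are finite $\nu$-almost everywhere, and dominated convergence gives the nontangential limit there. Locally, $\partial_\eta Y$ is $\pi$ times a Poisson integral, plus $O(\eta)$. So \eqref{eq:fatou} follows from the Lebesgue--Besicovitch differentiation theorem.

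For $\nu$-almost every $\lambda$ we can therefore define
\[
\Gamma_\lambda=\big\{(\mathsf y,\mathsf m)\in\R^2:\ (\mathsf y-Y_0(\lambda;\xi))(\mathsf m-m_0(\lambda;\xi))\ge0\ \text{ for all }\xi\in\mathbb Q\big\}.
\]
This is the nondecreasing curve $\xi\mapsto(Y_0,m_0)(\lambda;\xi)$ with its jumps filled in. It depends only on the initial data.

\begin{definition}
A real harmonic function $Y$ on $\C_+$ \emph{solves Problem} $\mathbf P(x,t)$ if the following hold.
\begin{enumerate}
\item[(P1)] $|Y|\le C(1+|\zeta|)^C(1+|\log\eta|)$ for some $C$, and $\Delta Y=2\pi m\nu$ on $\C$ with $m\in L^1_{\rm loc}(\nu)$.
\item[(P2)] $(Y(\lambda),m(\lambda))\in\Gamma_\lambda$ for $\nu$-almost every $\lambda$.
\item[(P3)] As $|\zeta|\to\infty$ in any sector,
\[
Y=\begin{cases}
\frac t2\Re\zeta+(x+o(1))\log|\zeta|&\text{in Regime I},\\[1mm]
\frac t6\Re\zeta^{3/2}+(x+o(1))\Re\zeta^{1/2}&\text{in Regime II}.
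\end{cases}
\]
\end{enumerate}
\end{definition}

Position and time enter only through (P3), so the problem can be solved at each $(x,t)$ separately.

\begin{remark}
Formal differentiation of (P2) gives $m_tY_x=m_xY_t$. Thus the density of states $\partial_xm\,\nu$ is transported with velocity $-Y_t/Y_x$, a ratio of logarithmic potentials of its current and density. In Regime I this is the kinetic equation of \cite{Spohn} in Lagrangian coordinates. We do not use the differentiated form.
\end{remark}

\section{Modeling Error Analysis}\label{sec:error}

We show that the curve $x\mapsto(Y^\eps,H^\eps)$ nearly slides along itself when $\eta$ is small. Let
\[
(Ku)_n=\tfrac12(a_nu_{n+1}-a_{n-1}u_{n-1}),\qquad f_n=V'(r_n)-e^{r_n}+1 .
\]
Then \eqref{eq:chain} is Flaschka's equation \cite{Fl} with a defect:
\begin{equation}\label{eq:lax}
\dot L=KL-LK+P,\qquad P=\operatorname{diag}(f_n-f_{n-1}).
\end{equation}

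\subsection{A pointwise identity for the fluxes}
A superscript $K$ denotes the rate of change obtained when $\phi$ and $\psi$ move with velocities $K\phi$ and $K\psi$, and $a_n$ moves according to \eqref{eq:chain}. These rates are defined in every configuration.

\begin{lemma}\label{lem:identity}
We have $\av{c^K}=\frac12\av{(z-v)g}$. For $s=n-1+\theta$ with $0<\theta<1$,
\begin{equation}\label{eq:identity}
h^Ky'-h'y^K=-2\beta\,\theta(1-\theta)\,y'\Re g_n ,
\end{equation}
and consequently
\begin{equation}\label{eq:jac}
|h^Ky'-h'y^K|\le\tfrac12k_n^{3/2}(\beta h')^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
If $u,w$ move with velocities $Ku,Kw$, direct differentiation gives
\begin{equation}\label{eq:WK}
W_n(u,w)^K=\tfrac12a_n\big[(Lu)_{n+1}w_n+(Lu)_nw_{n+1}-u_{n+1}(Lw)_n-u_n(Lw)_{n+1}\big].
\end{equation}
Put $b_n=a_n\phi_n\psi_{n+1}$, so that $a_n\phi_{n+1}\psi_n=1+b_n$. The choice $(u,w)=(\partial_z\phi,\psi)$ yields $c^K(n)=b_n+\frac12$. The first assertion follows from $(z-v_n)g_n=1+b_n+b_{n-1}$.

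The sums defining $A^K(n)$ and $B^K(n)$ telescope. Together with \eqref{eq:green} this gives
\[
(A^K+i\beta A)(n)=a_n\phi_{n+1}\bar\phi_n,\qquad(B^K+i\beta B)(n)=-a_n\psi_{n+1}\bar\psi_n .
\]
Multiply the conjugate of the first equation by the second, and take imaginary parts. With $Q=A^KB-AB^K=4ABy^K$, we obtain
\[
\beta Q(n)=-\Im\big[(1+\bar b_n)b_n\big]=-\Im b_n=h^K(n).
\]
On the $n$th cell $h^K$ is linear and $Q$ is quadratic. The leading coefficient of $Q$ is
\[
-2\Re\big[\bar g_n\big((K\phi)_n\psi_n-\phi_n(K\psi)_n\big)\big]=-2\Re g_n,
\]
because the inner bracket is $\frac12(W_n+W_{n-1})(\phi,\psi)=1$. Therefore
\[
4\beta ABy^K=h^K+2\beta\theta(1-\theta)\Re g_n .
\]
Comparison with \eqref{eq:dens} proves \eqref{eq:identity}.

Finally, $A(s)\ge\theta A(n)$ and $B(s)\ge(1-\theta)B(n-1)$ imply $\theta(1-\theta)y'\le k_n/4$. By \eqref{eq:dens} and \eqref{eq:k}, $\beta|g_n|\le(k_n\beta h')^{1/2}$. This gives \eqref{eq:jac}.
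\end{proof}

\subsection{Estimate of the non-integrable forces}

\begin{lemma}\label{lem:force}
The normalization of $\phi,\psi$ can be continued to $t>0$ in such a way that, uniformly in $x\in\R$ and for bounded $t$,
\begin{gather}
|\dot y-y^K|+\beta|\dot c-c^K|\le(1+|x|)\,o(\kappa^3),\label{eq:force}\\
(Y^\eps,Z^\eps)(\zeta;x+1,t)-(Y^\eps,Z^\eps)(\zeta;x,t)\to(Y_\per,Z_\per)(\zeta).\label{eq:periods}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1: Decomposition of the defect.} Write $P=\sum_{j\in\Z}P_j$, where
\[
P_j=(f_j-f_{j-1})e_je_j^T\ \ \text{in Regime I},\qquad P_j=f_j(e_je_j^T-e_{j+1}e_{j+1}^T)\ \ \text{in Regime II}.
\]
Let $j^*=j-1+\sigma$ and $\mu_j=\operatorname{tr}(GP_j)$. Then $GP_j\phi=\mu_j\phi$ for $s\le j$, and $GP_j\psi=\mu_j\psi$ for $s>j^*$. Moreover,
\begin{equation}\label{eq:alpha}
\frac{\|GP_j\phi\|}{A(j)^{1/2}}+\frac{\|GP_j\psi\|}{B(j^*)^{1/2}}+\beta\sum_n|(GP_jG)_{nn}|\le\alpha_j .
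\end{equation}
Here $\alpha_j=3|f_j-f_{j-1}|/\beta$ in Regime I. In Regime II, Lemma~\ref{lem:local} allows $\alpha_j=C|f_j|/(\beta\ell_j^2)$. In both cases
\begin{equation}\label{eq:small}
\sum_{j=1}^N\alpha_j=o(\kappa^3).
\end{equation}
In Regime I this holds because $\sum_{j=1}^N|f_j|\lesssim N|\gamma_\eps|$. In Regime II we have $|f_j|\lesssim|r_j|^3$, so $\sum_{j=1}^N|f_j|\lesssim E^{3/2}$. Since $E^{2/3}\ge\kappa^2$, \eqref{eq:ell} gives
\[
\kappa^{-3}\sum_{j=1}^N\alpha_j\le C(\zeta)\,\kappa^{-5}E^{13/6}=C(\zeta)\,(\kappa^{22}/\eps^{13})^{1/6}\to0 .
\]

\textbf{Step 2: Choice of normalization.} Let $n_0=-\lfloor\sigma\tau\rfloor$, a site next to $x=0$. Set
\[
(\phi^j,\psi^j)=\begin{cases}(GP_j\phi,\ GP_j\psi-\mu_j\psi),&j<n_0,\\(GP_j\phi-\mu_j\phi,\ GP_j\psi),&j\ge n_0.\end{cases}
\]
At each site the series over $j$ converge geometrically. Their sums decay at $-\infty$ and at $+\infty$, respectively. By \eqref{eq:lax}, the sequence $\dot\phi-K\phi-\sum_j\phi^j$ solves $Lu=zu$, so it equals $\omega_1\phi$. Likewise $\dot\psi-K\psi-\sum_j\psi^j=\omega_2\psi$.

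By \eqref{eq:WK}, $W_n(\phi,\psi)^K=0$. The quantity $W_n(\phi^j,\psi)+W_n(\phi,\psi^j)$ is independent of $n$, and vanishes on one side of $j$. Hence $\omega_1+\omega_2=0$. As $\omega_1$ is holomorphic in $z$, we can normalize so that $\omega_1=\omega_2=0$. Then $\dot y=y^K+\sum_jy^j$ and $\dot c=c^K+\sum_jc^j$, where $y^j,c^j$ are the variations induced by $(\phi^j,\psi^j)$.

\textbf{Step 3: Summation.} We have
\[
2y^j(s)=\frac1{A(s)}\Re\int_{-\infty}^s\bar\phi\,\phi^j-\frac1{B(s)}\Re\int_s^\infty\bar\psi\,\psi^j .
\]
The ratio $A(s)^{-1}\int_{-\infty}^s\bar\phi\,GP_j\phi$ equals $\mu_j$ for $s\le j$. For $s\ge j$ its modulus is at most $\alpha_j(A(j)/A(s))^{1/2}$, by \eqref{eq:alpha}. In particular $|\mu_j|\le\alpha_j$. The symmetric statements hold for $\psi$.

Next, $c^j(n)-c^j(n-1)=\phi^j_n\psi_n+\phi_n\psi^j_n=(GP_jG)_{nn}$. If $j<n_0$, then to the right of $j$ the sequence $\phi^j$ is proportional to $\psi$ and $\psi^j=0$, so $c^j(+\infty)=0$. Similarly $c^j(-\infty)=0$ if $j\ge n_0$. The entries $(GP_jG)_{nn}$ are proportional to $\psi_n^2$ to the right of $j$, and to $\phi_n^2$ to the left.

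It follows that $|y^j(s)|+\beta|c^j(s)|\lesssim\alpha_j$ for all $j$ and $s$. If $j$ lies at least $kN+2$ sites outside the interval between $n_0$ and $s$, with $k\in\mathbb N$, this bound improves by the factor $q^k$. Thus \eqref{eq:small} implies \eqref{eq:force}, provided $q\le\frac12$.

It remains to control $q$. The function $y^K$ is $N$-periodic. Also $y^{j+N}(s+N)-y^j(s)$ equals $-\Re\mu_j$ for $n_0-N\le j<n_0$, and vanishes otherwise. Hence $|\partial_\tau\log q|\le\sum_{j=1}^N\alpha_j$, that is, $\partial_t(\delta\log q)=o(1)$. By Lemma~\ref{lem:data}, $-\delta\log q\to Y_\per>0$ uniformly for bounded $t$. This gives $q\le\frac12$ and the first component of \eqref{eq:periods}. The second follows from Lemma~\ref{lem:CR}(a), by differentiating these harmonic functions of $\zeta$.
\end{proof}

\subsection{Consistency with the limit problem}

\begin{theorem}\label{thm:cons}
Uniformly for bounded $x$ and $t$,
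\begin{equation}\label{eq:rep}
\begin{aligned}
Z^\eps(\zeta;x,t)={}&\int_0^1(1-x')g^\eps(x',0)\,dx'+\int_0^1\!\!\int_{x'}^xg^\eps(x'',t)\,dx''dx'\\
&+\frac12\int_0^t\av{(\zeta-v^\eps)g^\eps}\,dt'+o(1).
\end{aligned}
\end{equation}
Fix $\zeta,x,\xi,t$, and let $(U,D)=(Y^\eps,H^\eps)(\zeta;x,t)-(Y^\eps,H^\eps)(\zeta;\xi,0)$. If $UD<0$, then
\begin{equation}\label{eq:area}
|U|\min\{|D|,\tfrac12H_\per\}\le Ct(1+|\zeta|)(\eta H_\per)^{1/2}+o(1),
\end{equation}
with $C$ independent of $\zeta$.
\end{theorem}

\begin{proof}
By \eqref{eq:scale}, $\partial_tZ^\eps=\kappa^{-1}(\dot c-\sigma g)$. Lemmas~\ref{lem:identity} and~\ref{lem:force} therefore give
\[
\frac d{dt}\int_0^1Z^\eps dx=\tfrac12\av{(\zeta-v^\eps)g^\eps}+o(1).
\]
Together with $\partial_xZ^\eps=g^\eps$ this is \eqref{eq:rep}.

The map $(x,t)\mapsto(Y^\eps,H^\eps)$ is locally Lipschitz, with Jacobian $J=\kappa^{-2}(\dot hy'-h'\dot y)$. By \eqref{eq:jac} and \eqref{eq:force}, on bounded sets,
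\[
|J|\le\tfrac12(k^\eps)^{3/2}(\eta\,\partial_xH^\eps)^{1/2}+o(1)(\partial_xY^\eps+\partial_xH^\eps).
\]
Use Cauchy--Schwarz, \eqref{eq:kbound} and \eqref{eq:periods}. For any interval $I$ of length at most one in a fixed bounded set,
\begin{equation}\label{eq:J}
\int_I|J|\,dx\le C(1+|\zeta|)(\eta H_\per)^{1/2}+o(1).
\end{equation}

Suppose $U>0>D$; the other case is symmetric. For a level $\mathsf h$ strictly between $H^\eps(x,t)$ and $H^\eps(\xi,0)$, define $X(t')$ by $H^\eps(X(t'),t')=\mathsf h$. This function is continuous, with $X(0)<\xi$ and $X(t)>x$. Hence $Y^\eps(X(t'),t')$ takes every value between $Y^\eps(\xi,0)$ and $Y^\eps(x,t)$.

Let $\mathsf h$ range over an interval of length $\min\{|D|,\frac12H_\per\}$. The image of the points $(X(t'),t')$ then covers a rectangle whose area is the left side of \eqref{eq:area}. By \eqref{eq:periods} and \eqref{eq:rep}, at each time these points lie in an interval of length at most one, inside a set bounded independently of $\eps$. The area formula and \eqref{eq:J} give \eqref{eq:area}.
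\end{proof}

\section{Stability}\label{sec:stab}

The stability of the limit problem takes the form of a comparison principle.

\begin{lemma}\label{lem:mono}
For $\nu$-almost every $\lambda$, any two points $(\mathsf y_1,\mathsf m_1)$ and $(\mathsf y_2,\mathsf m_2)$ of $\Gamma_\lambda$ satisfy $(\mathsf y_1-\mathsf y_2)(\mathsf m_1-\mathsf m_2)\ge0$.
\end{lemma}

\begin{proof}
For almost every $\lambda$, the function $m_0(\lambda;\cdot)$ is nondecreasing on $\mathbb Q$ and gains $1$ over each period. For bounded $\zeta$, the density $\partial_\xi Y_0\ge0$ is bounded above by a fixed function in $L^1(\T)$. Hence $Y_0(\lambda;\cdot)$ is uniformly continuous.

Suppose $\mathsf y_1>\mathsf y_2$ and $\mathsf m_1<\mathsf m_2$. Let $\xi_*=\sup\{\xi:m_0(\lambda;\xi)<\mathsf m_2\}$, which is finite. By the definition of $\Gamma_\lambda$, we have $Y_0(\lambda;\xi)\le\mathsf y_2$ for $\xi<\xi_*$ and $Y_0(\lambda;\xi)\ge\mathsf y_1$ for $\xi>\xi_*$. This contradicts uniform continuity.
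\end{proof}

\begin{theorem}\label{thm:comp}
If $Y_1$ solves $\mathbf P(x_1,t)$, $Y_2$ solves $\mathbf P(x_2,t)$ and $x_1<x_2$, then $Y_1\le Y_2$.
\end{theorem}

\begin{proof}
Let $u=Y_1-Y_2$ and $\Delta u=2\pi\mu$. Choose a smooth convex $\Phi$ with $0\le\Phi'\le1$ that vanishes exactly on $(-\infty,0]$. By Lemma~\ref{lem:mono}, the measure $\Phi'(u)\mu$ is nonnegative.

Let $\chi\ge0$ be a test function on $\C$, even in $\eta$. Since $\Phi(u)$ is subharmonic in $\C_+$, Green's formula gives
\[
\int_{\Im\zeta>\eta}\Phi(u)\Delta\chi\ge\int_{\Im\zeta=\eta}\big(\chi\,\Phi'(u)\,\partial_\eta u-\Phi(u)\,\partial_\eta\chi\big)\,d\lambda .
\]
The last term is $O(\eta|\log\eta|)$. On the support of $\chi$, $\partial_\eta u$ is $\pi$ times the Poisson integral of a compact restriction of $\mu$, plus $O(\eta)$. Move the Poisson kernel onto the bounded function $\chi\Phi'(u)$, which has nontangential limits $|\mu|$-almost everywhere. By dominated convergence, the right side tends to $\pi\int\chi\Phi'(u)\,d\mu\ge0$ as $\eta\to0$.

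Thus $\Phi(u)$ agrees off $\R$ with a subharmonic function on $\C$. It grows at most polynomially, by (P1) and the mean value inequality. By (P3), $u\to-\infty$ in every sector, so $\Phi(u)$ vanishes far out in every sector. Apply the Phragm\'en--Lindel\"of principle \cite[\S2.3]{Ran} in two sufficiently narrow angles around the real half axes. It shows that $\Phi(u)$ is bounded on $\C$. A bounded subharmonic function on $\C$ is constant, so $\Phi(u)=0$.
\end{proof}

\section{Convergence to the Continuum Limit}\label{sec:conv}

\subsection{The continuum limit for all times}

\begin{theorem}[Continuum limit]\label{thm:main}
Consider Regime I or Regime II, and let $t\ge0$ be arbitrary. Problem $\mathbf P(x,t)$ has a solution $Y(\cdot\,;x,t)$ for every $x\in\R$, which is unique for all but countably many $x$. As $\eps\to0$,
\[
g^\eps(\zeta;\cdot,t)\to2\partial_\zeta\partial_xY(\zeta;\cdot,t)\quad\text{in distributions, for every }\zeta\in\C_+ .
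\]
In Regime I, $r^\eps(\cdot,t)\rightharpoonup r^*$ as measures and $v^\eps(\cdot,t)\rightharpoonup v^*$ in $L^2(\T)$, where
\begin{equation}\label{eq:limI}
\partial_xY=\log|\zeta|-\tfrac12r^*-v^*\Re\zeta^{-1}+O(|\zeta|^{-2}).
\end{equation}
In Regime II, $(r^\eps+v^\eps)(\cdot,t)\rightharpoonup w^*(\cdot,t)$ in $L^2(\T)$, where
\begin{equation}\label{eq:limII}
2\partial_\zeta\partial_xY=\tfrac12\zeta^{-1/2}+\tfrac14w^*\zeta^{-3/2}+O(|\zeta|^{-5/2}).
\end{equation}
The expansions hold in sectors, with remainders measured in total variation on $\T$. In particular, $w^*$ depends only on $w_0$ and $t$.
\end{theorem}

\begin{proof}
\textbf{Step 1: Compactness.} By \eqref{eq:rep} and \eqref{eq:kbound}, $Z^\eps(\zeta;x,t)$ is locally bounded, uniformly in $\eps$. Given $x$, take $\zeta=i$ and $\xi$ so large that $D\le-H_\per$ in Theorem~\ref{thm:cons}. Then \eqref{eq:area} bounds $Y^\eps(i;x,t)$ from above. A large negative $\xi$ gives a lower bound.

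The functions $Y^\eps$ are monotone in $x$ and, by \eqref{eq:CR}, locally equi-Lipschitz in $\zeta$. By Helly's theorem, any subsequence has a further subsequence along which $Y^\eps\to Y$ for every $x$, locally uniformly in $\zeta$. By \eqref{eq:CR} and Montel's theorem, $Z^\eps\to Z:=2\partial_\zeta Y$, and $Z$ is holomorphic. So $Y$ is harmonic and $H^\eps\to\partial_\eta Y$.

\textbf{Step 2: Conditions (P1) and (P3).} In \eqref{eq:rep}, the term $\frac\zeta2\int_0^t\av{g^\eps}\,dt'$ tends to $\frac12t\zeta Z_\per$. The remaining terms form a finite sum of expressions $\pm\int b\,g^\eps$, over $\T$ or $\T\times[0,t]$, with $0\le b\le C(1+|v^\eps|)$ independent of $\zeta$.

Each $F_b=-\int b\,g^\eps$ has nonnegative imaginary part. Both $F_b(i)$ and $F_{b^{3/2}}(i)$ are bounded, by \eqref{eq:kbound} and H\"older's inequality. Pass to their limits along a subsequence. The Herglotz representation gives $|F_b|\le C(1+|\zeta|)^2/\eta$, and $\Im F_b$ has a locally finite boundary measure. For every $R>0$ we have $b\le R+R^{-1/2}b^{3/2}$, and hence, by \eqref{eq:periods},
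\[
\Im F_b\le CR\,H_\per+R^{-1/2}\Im F_{b^{3/2}}.
\]
The boundary measure of $\Im F_b$ is therefore absolutely continuous with respect to $\nu$. The boundary measure of $-\Im(\zeta Z_\per)$ is $\pi\lambda\nu$.

We conclude that $|Z|\le C(1+|\zeta|)^3/\eta$, and that $\partial_\eta Y\rightharpoonup\pi m\nu$ as $\eta\to0$ for some $m\in L^1_{\rm loc}(\nu)$. Integration gives (P1).

Inserting \eqref{eq:expI} or \eqref{eq:expII} in \eqref{eq:rep} gives, in sectors,
\[
Z=\frac t2+\frac x\zeta+O(|\zeta|^{-2})\qquad\text{or}\qquad Z=\frac t4\zeta^{1/2}+\frac x2\zeta^{-1/2}+O(|\zeta|^{-5/6}).
\]
Integration gives (P3).

\textbf{Step 3: Condition (P2).} Fix $\xi\in\mathbb Q$. Let $\lambda$ be a point at which the nontangential limits exist and \eqref{eq:fatou} holds, both for $Y$ and for $Y_0(\cdot\,;\xi)$. Suppose that $Y(\lambda)-Y_0(\lambda;\xi)$ and $m(\lambda)-m_0(\lambda;\xi)$ have a negative product. Then for each small $\eta$, the inequality \eqref{eq:area} applies at $\zeta=\lambda+i\eta$ once $\eps$ is small.

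Let $\eps\to0$, divide by $H_\per$, and then let $\eta\to0$. We obtain
\[
|Y(\lambda)-Y_0(\lambda;\xi)|\min\{|m(\lambda)-m_0(\lambda;\xi)|,\tfrac12\}\le C\lim_{\eta\to0}(\eta/H_\per)^{1/2}=0,
\]
a contradiction. Thus (P2) holds, and $Y$ solves $\mathbf P(x,t)$.

\textbf{Step 4: Uniqueness and identification.} By Theorem~\ref{thm:comp}, every solution of $\mathbf P(x,t)$ lies between $Y(\cdot\,;x-,t)$ and $Y(\cdot\,;x+,t)$. The difference of these functions is nonnegative and harmonic. It vanishes identically unless $x$ is a jump of the monotone function $Y(i;\cdot,t)$. This proves uniqueness outside a countable set. For the other $x$, the whole sequence $(Y^\eps,Z^\eps)$ converges, and so $g^\eps$ converges in distributions.

The energy bounds provide weak subsequential limits of $r^\eps$ and $v^\eps$. In Regime II they satisfy \eqref{eq:limII}, by \eqref{eq:expII}. In Regime I, \eqref{eq:expI} gives \eqref{eq:limI} up to a term independent of $\zeta$, and Lemma~\ref{lem:CR}(b) with $\zeta\to i\infty$ identifies that term. The expansions determine the limits, so the whole sequences converge.
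\end{proof}

\subsection{Validity of the higher order model}
We use Bourgain's theorem \cite{Bou} that the KdV flow on smooth periodic functions extends to a continuous global flow on $L^2(\T)$.

\begin{theorem}[Higher order model]\label{thm:kdv}
Let $w_0\in L^2(\T)$ have mean zero, and let $w^\delta$ solve \eqref{eq:kdv} with datum $w_0$. Then $w^\delta(\cdot,t)\rightharpoonup w^*(\cdot,t)$ in $L^2(\T)$ as $\delta\to0$, for every $t\ge0$. Consequently, in Regime II with $\delta=\eps/\kappa$,
\[
(r^\eps+v^\eps)(\cdot,t)-w^\delta(\cdot,t)\rightharpoonup0\quad\text{in }L^2(\T),\qquad\text{for every }t\ge0 .
\]
\end{theorem}

A Galilean transformation removes the restriction on the mean in the first assertion.

\begin{proof}
Fix $t$ and $\delta$. Choose a smooth solution $u$ of \eqref{eq:kdv}, whose datum is a trigonometric polynomial of mean zero, such that $\|u-w^\delta\|_{L^2}\le\delta$ at times $0$ and $t$.

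With $\delta$ still fixed, let $\eps\to0$ and $\kappa=\eps/\delta$. We recall the classical approximation argument \cite{SW}. Put
\begin{align*}
R_n(\tau)&=\tfrac12\kappa^2u\big(\eps(n+\tau),\eps\kappa^2\tau\big),\\
S_n(\tau)&=\tfrac12\kappa^2\big(u+\tfrac18\kappa^2u^2\big)\big(\eps(n-\tfrac12+\tau),\eps\kappa^2\tau\big).
\end{align*}
By Taylor expansion, $(R,S)$ satisfies \eqref{eq:chain} with residual $O(\eps^7)$, and $\dot R=O(\eps^3)$. Let $(r,v)$ be the solution with $r_n(0)=v_n(0)=R_n(0)$. Its relative energy
\[
\mathcal E=\big\langle\tfrac12(v-S)^2+V(r)-V(R)-V'(R)(r-R)\big\rangle
\]
satisfies $\mathcal E(0)\le C_\delta\eps^6$ and $\dot{\mathcal E}\le C_\delta(\eps^3\mathcal E+\eps^7\mathcal E^{1/2})$. Hence $\mathcal E=O(\eps^6)$ at $\tau=t\delta^2/\eps^3$. Therefore $r^\eps+v^\eps\to u$ in $L^2(\T)$ at times $0$ and $t$.

Choose $\eps=\eps(\delta)\le\delta^4$ so small that both errors are at most $\delta$. As $\delta\to0$ we have $\eps^2\ll\kappa^2\le\eps^{3/2}$. These chains thus lie in Regime II, with $r_0=v_0=w_0/2$. Theorem~\ref{thm:main} gives both assertions.
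\end{proof}

\section{Examples}\label{sec:ex}

We work in Regime II. For $x=\xi-\frac t4w_0(\xi)$, the function
\begin{equation}\label{eq:explicit}
Y_0(\zeta;\xi)+\tfrac t6\Re(\zeta-w_0(\xi))^{3/2}
\end{equation}
satisfies (P3). In the two examples below it also satisfies (P1), so only (P2) has to be checked.

\subsection{Before the shock}
Let $w_0\in C^1$, $M=\max w_0'>0$ and $tM<4$. For $\lambda>w_0(\xi)$, the second term in \eqref{eq:explicit} raises $Y$ by $\frac t6(\lambda-w_0(\xi))^{3/2}$ and leaves $\partial_\eta Y$ unchanged. The curve $\Gamma_\lambda$ is horizontal from $\xi$ up to the next point where $w_0=\lambda$. This piece has length
\[
\int\sqrt{\lambda-w_0}\,dx\ge\frac2{3M}(\lambda-w_0(\xi))^{3/2}.
\]
For $\lambda<w_0(\xi)$, the second term lowers $\partial_\eta Y$ by $\frac t4\sqrt{w_0(\xi)-\lambda}$ and leaves $Y$ unchanged. Along the vertical piece of $\Gamma_\lambda$ preceding $\xi$, $H_0$ changes by at least $\sqrt{w_0(\xi)-\lambda}/M$.

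So (P2) holds, and \eqref{eq:limII} gives $w^*(x,t)=w_0(\xi)$. Up to the breaking time, the limit is the Cauchy--Born solution of \eqref{eq:cb}.

\subsection{After the shock}
Let $w_0=-1$ on $(-\frac12,0)$ and $w_0=1$ on $(0,\frac12)$, and let $0<t<\frac12$. The entropy solution of \eqref{eq:cb} has a stationary shock at $0$, and equals $1$ on $(0,\frac12-\frac t4)$.

For $x$ in this interval, \eqref{eq:explicit} vanishes for $\lambda<1$, where its normal derivative is
\[
\frac{x+\frac t4-\frac t2(1-\lambda)}{2\sqrt{1-\lambda}}.
\]
Condition (P2) says that the numerator lies in $[0,\frac12]$ for $|\lambda|<1$. So \eqref{eq:explicit} solves $\mathbf P(x,t)$ precisely when $x\ge\frac34t$.

Take $0<x_1<\frac34t<x_2<\frac12-\frac t4$ outside the countable exceptional set, and let $\gamma=Y(\cdot\,;x_2,t)-Y(\cdot\,;x_1,t)$. Then $0\le\gamma\le Y_\per$, so $\gamma$ vanishes on $(-\infty,-1)$. It is harmonic off $(-\infty,1]$. By reflection it expands at infinity in real parts of odd powers of $\sqrt\zeta$, and \eqref{eq:limII} gives
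\[
\gamma-(x_2-x_1)\Re\sqrt{\zeta-1}=\tfrac12\Re\zeta^{-1/2}\int_{x_1}^{x_2}(1-w^*)\,dx+O(|\zeta|^{-3/2}).
\]
The left side is nonnegative by the minimum principle. It is not identically zero, since \eqref{eq:explicit} does not solve $\mathbf P(x_1,t)$. By Harnack's inequality it is at least $c/\eta$ at $\zeta=i\eta$ for $\eta\ge1$, with $c>0$. Hence
\[
\int_{x_1}^{x_2}(1-w^*)\,dx>0 .
\]
The continuum limit, for instance of a Lennard-Jones chain, is therefore not the entropy solution. The line $x=\frac34t$ is the harmonic edge of the dispersive shock of Gurevich and Pitaevskii \cite{GP}.

\section{Conclusion and future work}\label{sec:concl}

We have identified the continuum limit of a periodic chain at all times, for nearly Toda potentials at finite amplitude and for general potentials at small amplitude. In the second case the strain gradient term decides the limit at leading order after a shock. The convergence is weak, and we have given no rate.

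The first open direction is a fixed non-integrable potential at finite amplitude, about which our theorems say nothing. The exponent $13/11$ comes from using only the energy to bound the defect in \eqref{eq:small}. A pointwise bound $|r_n|+|v_n|\lesssim\kappa^2$, which we have not proved, would replace it by $2/3$.

The second direction concerns interactions beyond nearest neighbours and the full sixth order equation associated with the energy of \cite{WWZ}, of which we have justified only the one-way reduction. Their linear dispersion differs from that of the Toda chain, so high frequencies would need separate control.

The third direction is higher dimensions, where we know of no analogue of the identity \eqref{eq:identity}.

\end{document}
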